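\documentclass[a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Fill}{FillArea}
\DeclareMathOperator{\sign}{sign}

\title[Systolic groups are asymptotically CAT(0)]{Systolic and small cancellation groups are asymptotically CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We equip the vertex set of every systolic complex, and of every quadric complex, with a canonical metric that is bi-Lipschitz to the graph metric and has $\CAT(0)$ asymptotic cones. It follows that systolic groups and finitely presented $C(6)$ and $C(4)$--$T(4)$ small cancellation groups are asymptotically $\CAT(0)$. This settles the large-scale form of the question whether these groups are $\CAT(0)$. We prove a sharp isoperimetric inequality for van Kampen diagrams with respect to the new metric, and we transfer it to the cones by means of the Ikonen--Wenger ultralimit of Sobolev maps.
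\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Background}
Non-positive curvature comes in a metric and in a combinatorial form. The metric form is the $\CAT(0)$ condition \cite{BH99}. The combinatorial form begins with the small cancellation conditions $C(6)$ and $C(4)$--$T(4)$. It continues with the \emph{systolic} complexes of Chepoi, Januszkiewicz--\'Swi\k{a}tkowski and Haglund \cite{Che00,JS06,Hag03} and the \emph{quadric} complexes of Hoda \cite{Hod20}. In these complexes every minimal van Kampen diagram is $\CAT(0)$ when it is built from regular triangles or squares, respectively. The complex itself need not be $\CAT(0)$.

It has often been asked whether the corresponding groups act geometrically on some other $\CAT(0)$ space. Positive answers are known under additional assumptions, for instance for two-dimensional systolic complexes, for systolic complexes whose links are large in terms of the dimension \cite{JS06}, and for $C'(1/6)$ and $C'(1/4)$--$T(4)$ groups \cite{Wis04}.

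The question has a large-scale form, based on a notion that goes back to Gromov \cite{Gro93} and was developed by Kar \cite{Kar11}. A geodesic space is \emph{asymptotically $\CAT(0)$} if all its asymptotic cones are $\CAT(0)$. We call a group asymptotically $\CAT(0)$ if it has a metrically proper and cobounded isometric action on such a space. This class contains all $\CAT(0)$ groups and all hyperbolic groups, whereas a recent preprint \cite{Ope26} constructs a hyperbolic group that is not $\CAT(0)$. Durham--Minsky--Sisto \cite{DMS25} showed that the class also contains the colorable hierarchically hyperbolic groups, among them mapping class groups. Their work, like Bowditch's earlier result on asymptotic cones \cite{Bow16}, relies on a median structure, which is not available for systolic groups in general.

For systolic complexes, the closest earlier results are Elsner's theory of flats \cite{Els09} and the Euclidean geodesics of Osajda--Przytycki \cite{OP09}. The latter satisfy a coarse convexity inequality with respect to the graph metric. To our knowledge it has been open whether systolic, $C(6)$ or $C(4)$--$T(4)$ groups are asymptotically $\CAT(0)$, and even whether their asymptotic cones are bi-Lipschitz to $\CAT(0)$ spaces. We answer both questions positively.

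\subsection{A metric with $\CAT(0)$ asymptotic cones}
The graph metric cannot be used, since a flat rescales to a normed plane whose unit ball is a hexagon or a square. Our main theorem says that it is enough to correct the metric along flat regions. No assumption on dimension or local finiteness is made.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be the $1$-skeleton of a systolic or of a quadric complex, with vertex set $V$ and graph metric $d$. There is a complete geodesic space $(Y(\Gamma),d^*)$ containing $V$ with the following properties.
\begin{enumerate}
\item Every point of $Y(\Gamma)$ is within distance $2$ of $V$. On $V$ we have $c\,d\le d^*\le d$, where $c=\sqrt3/2$ in the systolic case and $c=1/\sqrt2$ in the quadric case.
\item The action of the automorphism group of $\Gamma$ on $V$ extends to an isometric action on $Y(\Gamma)$.
\item If $(\Gamma_m)$ is any sequence of such graphs and $\lambda_m\to\infty$, then every ultralimit of the spaces $(Y(\Gamma_m),\lambda_m^{-1}d^*)$ is $\CAT(0)$.
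\end{enumerate}
\end{theorem}

\subsection{Applications}
A group is systolic, or quadric, if it acts properly and cocompactly by automorphisms on a complex of that kind.

\begin{corollary}\label{cor:groups}
Systolic groups and quadric groups are asymptotically $\CAT(0)$. In particular, this holds for finitely presented $C(6)$ groups, finitely presented $C(4)$--$T(4)$ groups, and Artin groups of large type. Every asymptotic cone of such a group, taken with a word metric, is bi-Lipschitz to a $\CAT(0)$ space.
\end{corollary}

The error in the triangle comparison does not depend on the complex.

\begin{corollary}\label{cor:uniform}
There is a function $\psi\colon(0,\infty)\to[0,\infty)$ with $\psi(r)/r\to0$ as $r\to\infty$ such that the following holds for all $\Gamma$ as above. If $p,q$ lie on a geodesic triangle in $Y(\Gamma)$ of perimeter at most $r$, then their Euclidean comparison points satisfy
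\[
d^*(p,q)\le|\bar p-\bar q|+\psi(r).
\]
\end{corollary}

\subsection{Outlines of the proofs and additional results}
The proof of Theorem~\ref{thm:main} compares areas rather than triangles. By a theorem of Lytchak--Wenger \cite{LW18}, extended to non-proper spaces by Stadler--Wenger \cite{SW25}, a complete length space with the Euclidean isoperimetric inequality is $\CAT(0)$. This criterion was applied to asymptotic cones in \cite{Wen19,SW25}. Ikonen--Wenger \cite{IW26} constructed ultralimits of Sobolev maps and deduced that filling areas are lower semicontinuous along arbitrary ultraconvergent sequences of complete length spaces. We apply their theorem to a sequence of van Kampen diagrams. The benefit is that all errors which are subquadratic in the boundary length disappear in the limit.

The distance $d^*$ between two vertices is realized by a chain of \emph{steps}. A step is either an edge, of cost $1$, or a jump inside a flat region, whose cost is its Euclidean length plus $2$. A closed chain of steps is a \emph{polygon}. An \emph{optimal filling} of a polygon is a diagram with the fewest cells among all diagrams whose boundary joins the consecutive vertices of the polygon by geodesics of $\Gamma$. We write $|D|$ for the area of a diagram $D$ whose cells are regular with unit sides. The combinatorial core of the paper is the following inequality.

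\begin{theorem}\label{thm:polygon}
Let $D$ be an optimal filling of a polygon of total cost $L$, each of whose steps has cost at most $\mu$. Then
\[
4\pi|D|\le\Bigl(L+\frac{2\mu}{\tau^2}\Bigr)^2+2\tau L^2\quad\text{for every }\tau>0 .
\]
\end{theorem}

The difficulty is that the boundary of $D$ can be longer than $L$ by a definite factor, and $D$ may stay far from the flat region in which a jump takes place. We show that the jump is nevertheless visible from $D$. The distances to two distant vertices of the flat region are almost convex along the straight parts of the boundary. From them we build a planar region that can be glued to $D$ without creating positive curvature and that shortens the boundary by the right amount. Straightening a combinatorial geodesic inside a flat region is also the idea behind the Euclidean geodesics of \cite{OP09}.

\subsection{Final remark and structure of the paper}
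The space $Y(\Gamma)$ is in general not locally compact, so the actions we obtain are cobounded rather than cocompact. We make no claim about actions on genuine $\CAT(0)$ spaces.

Section~\ref{sec:prelim} collects the results we quote, and Section~\ref{sec:space} defines $Y(\Gamma)$. Theorem~\ref{thm:polygon} is proved in Section~\ref{sec:polygon}. In Section~\ref{sec:flat} we compare the metric of a minimal diagram with $d^*$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and the corollaries in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Ultralimits and filling areas}
We fix a non-principal ultrafilter $\omega$ on $\N$ and write $X_\omega$ for the ultralimit of a sequence $(X_m)$ of pointed metric spaces. It is complete, and it is geodesic if the $X_m$ are length spaces. A sequence of loops $\gamma_m\colon\Sph^1\to X_m$ is \emph{Lipschitz bounded} if the Lipschitz constants and the distances to the base points are bounded. For complete length spaces, every Lipschitz loop $\gamma$ in $X_\omega$ is the pointwise ultralimit of a Lipschitz bounded sequence whose lengths satisfy $\lim_\omega\ell(\gamma_m)=\ell(\gamma)$; see \cite[Corollary 2.6]{LWY20}.

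For a Lipschitz loop $\gamma$ in a complete space $X$, let $\Fill_X(\gamma)$ be the infimum of the parametrized Hausdorff areas of the maps in $W^{1,2}(\mathbb D,X)$ with trace $\gamma$. Here $\mathbb D$ is the unit disc; the definitions can be found in \cite[Section 3]{IW26}. Lipschitz discs are admissible, and $1$-Lipschitz maps do not increase filling areas.

\begin{theorem}[{\cite[Theorem 1.7]{IW26}}]\label{thm:IW}
Let $(X_m)$ be complete pointed length spaces and let $(\gamma_m\colon\Sph^1\to X_m)$ be Lipschitz bounded, with ultralimit $\gamma$. Then
\[
\Fill_{X_\omega}(\gamma)\le\lim\nolimits_\omega\Fill_{X_m}(\gamma_m).
\]
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{SW25}}]\label{thm:SW}
A complete length space $X$ is $\CAT(0)$ if every Lipschitz loop $\gamma$ in $X$ satisfies $\Fill_X(\gamma)\le\ell(\gamma)^2/4\pi$.
\end{theorem}

\subsection{Graphs}\label{sec:graphs}
Throughout, $\Gamma$ is a connected simplicial graph of one of two types.
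\begin{itemize}
\item[(T)] Every isometrically embedded cycle has length $3$.
\item[(S)] Every isometrically embedded cycle has length $4$.
\end{itemize}
These are the \emph{bridged} and the \emph{hereditary modular} graphs. They are exactly the $1$-skeleta of systolic complexes \cite{Che00} and of quadric complexes \cite{Hod20}, respectively. We write $x\sim y$ for adjacent vertices.

In type (T), every embedded cycle of length $4$ or $5$ has a diagonal. In type (S), the graph is bipartite, and every embedded $6$-cycle has two opposite vertices that are adjacent. Both statements are immediate from the definitions. We also use the following known facts.
\begin{itemize}
\item In type (T), balls are convex: they contain every geodesic between two of their vertices. Moreover, two adjacent vertices at distance $k$ from a vertex $z$ have a common neighbor at distance $k-1$ from $z$. See \cite{SC83,FJ87,Che00}.
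\item In type (S), any three vertices have a median, that is, a vertex lying on a geodesic between each two of them. See \cite{Ban88}.
\end{itemize}

\begin{lemma}\label{lem:descent}
Let $x_-,x,x_+$ be a geodesic and let $z$ be a vertex with $d(z,x_-)+d(z,x_+)<2d(z,x)$. Then $x_-$ and $x_+$ have a common neighbor $q$ with $d(z,q)<d(z,x)$.
\end{lemma}

\begin{proof}
Let $k=d(z,x)$. In type (S), both $x_-$ and $x_+$ are at distance $k-1$ from $z$, and we take a median of $z,x_-,x_+$.

In type (T) we may assume that $d(z,x_-)=k-1$ and $d(z,x_+)\le k$. Convexity of balls gives $d(z,x_+)=k$. Let $q$ be a common neighbor of $x$ and $x_+$ at distance $k-1$ from $z$. Then $q\ne x_-$, because $x_-\not\sim x_+$. The path $x_-,x,q$ leaves the ball of radius $k-1$ about $z$, so it is not a geodesic. Hence $q\sim x_-$.
\end{proof}

\subsection{The model lattice}
Put $\theta=\pi/3$ in type (T) and $\theta=\pi/2$ in type (S), and let
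\[
s=\sin(\theta/2),\qquad c=\cos(\theta/2),\qquad e_1=(-s,c),\qquad e_2=(s,c).
\]
Note that $s\le c$. The lattice $\Lambda=\mathbb Ze_1+\mathbb Ze_2$ is the vertex set of the tiling of $\R^2$ by unit triangles or unit squares. Its graph norm $\|ae_1+be_2\|$ equals $\max\{|a|,|b|,|a+b|\}$ in type (T) and $|a|+|b|$ in type (S). The Euclidean norm satisfies $c\|v\|\le|v|\le\|v\|$. We set $B_r=\{v\in\Lambda:\|v\|\le r\}$.

\subsection{Diagrams}
A \emph{diagram} is a compact contractible planar $2$-complex $D$ together with a map $f$ from its $1$-skeleton to $\Gamma$ that sends edges to edges. Its cells are triangles in type (T) and squares in type (S). We give $D$ the length metric in which edges have length one and cells are regular. A diagram is a tree-like union of edges and closed discs, its \emph{disc components}.

A cycle that is not isometrically embedded splits into shorter closed paths. Hence every closed edge path $\beta$ in $\Gamma$ is the image of the boundary path of a diagram. Let $A(\beta)$ be the least possible number of cells, and call a diagram \emph{minimal} if it attains this number. By van Kampen's lemma, $A$ is subadditive under cutting and pasting, and subdiscs of minimal diagrams are minimal.

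The four corners of a square in a minimal diagram have distinct images, since otherwise its boundary would be mapped to a path with $A=0$. By Section~\ref{sec:graphs}, a closed path of length $2\le k\le5$ has $A\le k-2$ in type (T), and a closed path of length $2k\le6$ has $A\le k-1$ in type (S). Applying this to the boundary of the star of a vertex gives the standard fact that
\begin{center}
\emph{the angle at each interior vertex of a minimal diagram is at least $2\pi$.}
\end{center}

We need two isoperimetric inequalities. First, a piecewise Euclidean disc $\Delta$ whose interior cone angles are at least $2\pi$ is $\CAT(0)$ and satisfies
\begin{equation}\label{eq:euclid}
4\pi|\Delta|\le\ell(\partial\Delta)^2;
\end{equation}
see \cite{BH99} and \cite[\S2]{BZ88}. Second, every closed edge path $\beta$ satisfies
\begin{equation}\label{eq:lattice}
A(\beta)\le\ell(\beta)^2/k_0,\qquad k_0=6\text{ in type (T)},\quad k_0=16\text{ in type (S)}.
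\end{equation}
Indeed, it suffices to bound the number of cells in a disc component of a minimal diagram in terms of its perimeter $\ell$. For triangles this is done in \cite{Els09}; see also \cite{ABH18}. For squares, there are $\ell/2$ dual curves, two of them cross at most once, and no three cross pairwise. By Mantel's theorem there are at most $\ell^2/16$ crossings, that is, squares.

\section{The space $Y(\Gamma)$}\label{sec:space}
For every integer $r\ge1$ and every distance preserving map $\varphi\colon(B_{5r},\|\cdot\|)\to(V,d)$, take a copy of the Euclidean convex hull of $B_r$. Join each point $v\in B_r$ of this copy to $\varphi(v)$ by a segment of length $1$. Let $Y(\Gamma)$ be the union of $\Gamma$ with all these pieces, and let $d^*$ be its length metric.

A \emph{step} is a pair $(x,y)$ of vertices, together with a \emph{cost}, of one of two kinds.
\begin{itemize}
\item An \emph{edge step} has $x\sim y$ and cost $1$.
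\item A \emph{flat step} has $x=\varphi(v)$ and $y=\varphi(w)$, with $\varphi$ as above and distinct $v,w\in B_r$. Its cost is $|w-v|+2$.
\end{itemize}
The distance $d^*$ between two vertices is the infimum of the total costs of the chains of steps that join them. Costs are at least $1$ and take only finitely many values below any bound, so the infimum is attained. Each added piece is compact and meets $\Gamma$ in finitely many vertices, through segments of length $1$. It follows that $Y(\Gamma)$ is complete and geodesic. The cost of a step $(x,y)$ is at least $c\,d(x,y)$, which gives property (1) of Theorem~\ref{thm:main}. Automorphisms permute the maps $\varphi$, which gives property (2).

After a rotation of $\Lambda$, a flat step satisfies $w-v=ae_1+be_2$ with $a,b\ge0$. We call $(a,b)$ its \emph{shape}; then $d(x,y)=a+b$. The next lemma contains all that we will use about flat steps in Section~\ref{sec:polygon}.

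\begin{lemma}\label{lem:poles}
Let $(x,y)$ be a flat step of shape $(a,b)$ and let $n=a+b$. There are vertices $z,\bar z$ with $d(z,x)+d(x,\bar z)=d(z,\bar z)$ such that the following holds for every geodesic $x=x_0,\dots,x_n=y$. Each of the sequences $d(z,x_j)$ and $-d(\bar z,x_j)$ has exactly $b$ increments equal to $1$. The other increments equal $0$ in type \textup{(T)} and $-1$ in type \textup{(S)}.
\end{lemma}

\begin{proof}
Since $n\le2r$, the points $v+n(e_1-e_2)$ and $w-n(e_1-e_2)$ belong to $B_{5r}$. Let $z$ and $\bar z$ be their images under $\varphi$, and write $g=d(z,\cdot)$ and $\bar g=d(\bar z,\cdot)$. Computing in $\Lambda$, we find
\begin{align*}
\text{(T)}\quad&g(x)=\bar g(y)=n,&&g(y)=\bar g(x)=n+b,&&d(z,\bar z)=2n+b,\\
\text{(S)}\quad&g(x)=\bar g(y)=2n,&&g(y)=\bar g(x)=2n+b-a,&&d(z,\bar z)=3n+2b.
\end{align*}
In type (S) all increments are $\pm1$, and the claim follows.

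In type (T) it remains to show that $g$ and $-\bar g$ are non-decreasing along the geodesic. Convexity of balls gives $\bar g(x_j)\le\bar g(x)$, and so $g(x_j)\ge d(z,\bar z)-\bar g(x)=g(x)$ for all $j$. By convexity again,
\[
g(x_j)\le\max\{g(x),g(x_{j+1})\}=g(x_{j+1}).
\]
The argument for $\bar g$ is the same with the roles of $(x,z)$ and $(y,\bar z)$ exchanged.
\end{proof}

\section{Proof of Theorem~\ref{thm:polygon}}\label{sec:polygon}
Let $(D,f)$ be an optimal filling of a polygon. It is in particular a minimal diagram. Its boundary path is divided into \emph{sides}, one for each step, and $f$ maps every side to a geodesic. Hence no side visits a vertex twice. The boundary path has length at most $L/c\le\sqrt2L$.

\subsection{Convexity along straight boundary}
Call a vertex $p$ \emph{free} if it is interior to a side, belongs to a disc component, and is not a cut vertex of $D$. The cells at $p$ then form a fan between the two neighbors $p_-,p_+$ of $p$ on the side. An \emph{inner neighbor} of $p$ is a neighbor in $D$ along an interior edge of this fan.

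\begin{lemma}\label{lem:free}
The angle of $D$ at a free vertex $p$ is at least $\pi$. If it equals $\pi$, then the inner neighbors of $p$ do not lie on the side through $p$, and their images are adjacent to every common neighbor $q$ of $f(p_-)$ and $f(p_+)$.
\end{lemma}

\begin{proof}
We omit $f$ from the notation, so adjacency refers to $\Gamma$. We have $d(p_-,p_+)=2$, and the side may be rerouted through any common neighbor of $p_-$ and $p_+$.

\emph{Type \textup{(T)}.} The fan is not a single triangle, as $p_-\not\sim p_+$. If it had two triangles, rerouting through the inner neighbor would remove both, contrary to optimality. So the angle is at least $\pi$.

Suppose that there are three triangles, with outer boundary $p_-,h,h',p_+$. If $h'\sim p_-$, then rerouting through $h'$ replaces three cells by one. Thus $h'\not\sim p_-$, and likewise $h\not\sim p_+$. These relations and $p_-\not\sim p_+$ show that $q,p_-,h,h',p_+$ is an embedded $5$-cycle, and that its diagonals can only start at $q$. Say $q\sim h$. The $4$-cycle $q,h,h',p_+$ then forces $q\sim h'$.

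\emph{Type \textup{(S)}.} If the fan were a single square, rerouting through its fourth corner would remove it. So the angle is at least $\pi$.

Suppose that there are two squares, with outer boundary $p_-,h_-,h,h_+,p_+$. If $h_-\sim p_+$, then rerouting through $h_-$ replaces two cells by at most one. Thus $h_-\not\sim p_+$, and likewise $h_+\not\sim p_-$. Together with bipartiteness, this shows that $q,p_-,h_-,h,h_+,p_+$ is an embedded $6$-cycle. Its only possible pair of adjacent opposite vertices is $q,h$. Hence $q\sim h$.

In both types we have seen that the inner neighbors differ from $p_\pm$. They are adjacent to $p$ and the side is a geodesic, so they do not lie on the side.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $p_0,\dots,p_n$ be a side, and let $J$ be a set of indices $j$ for which $p_j$ is free and has angle $\pi$. For $j\in J$ fix an inner neighbor $h_j$ of $p_j$. Then for every $z\in V$ there is a geodesic $x_0,\dots,x_n$ with $x_j=f(p_j)$ for $j\notin J$, and with
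\[
x_j\sim f(h_j)\quad\text{and}\quad 2d(z,x_j)\le d(z,x_{j-1})+d(z,x_{j+1})\quad\text{for }j\in J.
\]
\end{lemma}

\begin{proof}
Consider the maps $f'$ for which $(D,f')$ is an optimal filling and which agree with $f$ at all vertices other than the $p_j$ with $j\in J$. Choose one that minimizes $\sum_jd(z,f'(p_j))$, and put $x_j=f'(p_j)$. By Lemma~\ref{lem:free}, the vertices $h_j$ are not on the side. Thus $x_j\sim f'(h_j)=f(h_j)$.

Suppose that the inequality fails at some $j\in J$. Lemma~\ref{lem:descent} gives a common neighbor $q$ of $x_{j-1}$ and $x_{j+1}$ that is closer to $z$ than $x_j$. By Lemma~\ref{lem:free}, applied to $(D,f')$, we can redefine $f'(p_j)=q$ and still have a diagram. The side remains a geodesic, and no other side passes through $p_j$. So the new diagram is an optimal filling with a smaller sum, a contradiction.
\end{proof}

\subsection{Shortening the boundary}

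\begin{proposition}\label{prop:component}
Let $\Delta$ be a disc component of $D$, and let $L_\Delta$ be the total cost of the steps whose sides have an edge on $\partial\Delta$. Then $4\pi|\Delta|\le L_\Delta^2$.
\end{proposition}

\begin{proof}
The boundary path of $D$ can leave $\partial\Delta$ only at a cut vertex, and it returns at the same vertex. Therefore each side counted in $L_\Delta$ runs along $\partial\Delta$ in a single arc, and the interior vertices of this arc are free. We will glue a planar region to each arc. All new interior points will have angle at least $2\pi$, and the arc will be replaced by a boundary curve whose length is at most the cost of the step. The proposition then follows from \eqref{eq:euclid}, applied to the enlarged disc.

For an edge step, or a flat step of shape $(a,b)$ with $ab=0$, the arc is already short enough. So consider a flat step with $a,b\ge1$, and let $n=a+b$. Let $p_0,\dots,p_n$ be its side, with the arc running from $p_{t_0}$ to $p_{t_1}$. Let $J$ be the set of integers $j\in(t_0,t_1)$ for which the angle at $p_j$ is $\pi$. We call the remaining integers in $(t_0,t_1)$ \emph{reflex}. By Lemma~\ref{lem:free}, the angle at the corresponding vertices is at least $\pi+\theta$. Put
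\[
\sigma=s\,\frac{b-a}{n},\qquad\kappa=\sqrt{c^2+\sigma^2}.
\]
Then $|\sigma|<s$ and $\kappa<1$. Since $ae_1+be_2=n(\sigma,c)$, the cost of the step is $\kappa n+2$.

\smallskip
\emph{Step 1: a width function.} Let $z,\bar z$ be as in Lemma~\ref{lem:poles}. Lemma~\ref{lem:convex}, applied to $z$ and to $\bar z$, gives geodesics $(x_j)$ and $(\bar x_j)$. They satisfy $d(x_j,\bar x_j)\le2$ for all $j$. Define continuous functions $\eta,\bar\eta$ on $[0,n]$ that vanish at $0$ and have the following slopes on $[j-1,j]$:
\begin{itemize}
\item $\eta'=s$ if $d(z,x_j)-d(z,x_{j-1})=1$, and $\eta'=-s$ otherwise;
\item $\bar\eta'=-s$ if $d(\bar z,\bar x_j)-d(\bar z,\bar x_{j-1})=-1$, and $\bar\eta'=s$ otherwise.
\end{itemize}
By Lemma~\ref{lem:poles} we have $\eta(n)=\sigma n$ and $\bar\eta(n)=-\sigma n$. By the same lemma, $\eta(j)+\bar\eta(j)$ equals
\[
d(z,x_j)+d(\bar z,\bar x_j)-d(z,\bar z)
\]
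in type (T), and $s$ times this number in type (S). Hence $\eta+\bar\eta\ge-2$. By Lemma~\ref{lem:convex}, both functions are convex near every $j\in J$. Consequently the piecewise linear function
\[
\rho(t)=1+\max\{\eta(t)-\sigma t,\ \bar\eta(t)+\sigma t\}
\]
is non-negative, satisfies $\rho(0)=\rho(n)=1$, and is convex near every non-reflex point of $(t_0,t_1)$. Its slopes are of the form $\pm s\pm\sigma$. In particular,
\begin{equation}\label{eq:ends}
\rho(t_0)+\rho(t_1)\le2+(s+|\sigma|)(t_0+n-t_1).
\end{equation}

\smallskip
\emph{Step 2: the region.} Let $\xi$ be a piecewise linear function on $[t_0,t_1]$ with $\xi'=s\,\sign(\rho')$. Since $|\sigma|<s$, the function $\xi-\rho$ has slopes $\pm\sigma$. Moreover, $\xi'$ can jump down only at reflex points. Set
\[
\zeta(t)=\max\bigl\{\xi(t)-\rho(t),\ \ \xi(t_0)-s(t-t_0),\ \ \xi(t_1)-s(t_1-t)\bigr\}.
\]
Then $\zeta\le\xi$, with equality at $t_0$ and $t_1$. The curve $t\mapsto(\xi(t),ct)$ has unit speed. Along this curve we glue the region
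\[
\Omega=\{(u,ct):t_0\le t\le t_1,\ \zeta(t)\le u\le\xi(t)\}\subset\R^2
\]
to the arc, matching the parameter $t=j$ with $p_j$. The result is again a disc.

The point of the arc with parameter $t$ becomes interior exactly when $\zeta(t)<\xi(t)$. The angle of $\Omega$ there is $\pi+\theta$, $\pi$ or $\pi-\theta$, according to whether $\xi'$ jumps up, does not jump, or jumps down. The angle of $\Delta$ is at least $\pi$, and it is at least $\pi+\theta$ in the last case. So the total angle is at least $2\pi$.

\smallskip
\emph{Step 3: the new boundary.} The curve $t\mapsto(\zeta(t),ct)$ has speed $\kappa$ where $\zeta=\xi-\rho$, and speed $1$ elsewhere. At $t_0$, the second term in the definition of $\zeta$ exceeds the first by $\rho(t_0)$, and this difference decreases at rate at least $s-|\sigma|$. The third term behaves symmetrically at $t_1$. Hence the curve has length at most
\[
\kappa(t_1-t_0)+\frac{1-\kappa}{s-|\sigma|}\bigl(\rho(t_0)+\rho(t_1)\bigr).
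\]
From $1-\kappa^2=s^2-\sigma^2$ we get
\[
\frac{1-\kappa}{s-|\sigma|}=\frac{s+|\sigma|}{1+\kappa}.
\]
Since $s\le c$, we also have $(s+|\sigma|)^2\le2\kappa^2\le\kappa(1+\kappa)$, and in particular $s+|\sigma|\le1+\kappa$. By \eqref{eq:ends}, the length is therefore at most
\[
\kappa(t_1-t_0)+2+\kappa(t_0+n-t_1)=\kappa n+2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polygon}]
We may assume that $L>0$. The perimeters of the disc components add up to at most $\sqrt2L$. By \eqref{eq:euclid}, the components of perimeter less than $\tau L$ contribute at most $2\tau L^2$ to $4\pi|D|$. The number $N$ of the remaining components satisfies $N\le\sqrt2/\tau$.

Two distinct components are separated by a cut vertex, so their boundary edges lie in two complementary arcs of the boundary path of $D$. Hence at most two sides have edges on both. If the $i$-th side has edges on $n_i$ of the $N$ large components, it follows that
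\[
\sum_i\max\{n_i-1,0\}\le\sum_i\binom{n_i}2\le2\binom N2\le\frac2{\tau^2}.
\]
Thus the numbers $L_\Delta$ of the large components add up to at most $L+2\mu/\tau^2$. Proposition~\ref{prop:component} completes the proof.
\end{proof}

\section{Flat regions in minimal diagrams}\label{sec:flat}
In this section $(D,f)$ is a minimal diagram with boundary length $M$. A vertex is \emph{singular} if it lies on the boundary or has angle greater than $2\pi$. Let $\Sigma$ be the set of singular vertices. Disc components are $\CAT(0)$. So if a vertex $p$ is at distance more than $R+1$ from $\Sigma$, then the ball of radius $R$ about $p$ can be identified, together with its cells, with the Euclidean ball about $0$ in the model tiling.

The first lemma is a weak form of results of Elsner \cite{Els09} in type (T). We include a short proof that covers both types.

\begin{lemma}\label{lem:isometric}
Let $r\ge1$ be an integer and $R=300r^2$. If the vertex $p$ is at distance more than $R+1$ from $\Sigma$, then under the above identification $f$ is distance preserving on $(B_{5r},\|\cdot\|)$.
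\end{lemma}

\begin{proof}
Let $v,w\in B_{5r}$ and $n=\|w-v\|\le10r$, and suppose that $d(f(v),f(w))\le n-1$. There is a lattice path of length $n$ from $v$ to $w$ that consists of at most two straight segments and turns through the angle $\theta$. It lies on the boundary of a regular lattice hexagon, or lattice square, $\Pi$ of side $n^2$. This polygon is contained in the ball of radius $R$.

Let $\ell\ge4n^2$ be the perimeter of $\Pi$. Then $\Pi$ has exactly $\ell^2/k_0$ cells, and it is a minimal diagram. On the other hand, we can cut $f(\partial\Pi)$ along a geodesic from $f(v)$ to $f(w)$ into closed paths of lengths at most $\ell-1$ and $2n$. By \eqref{eq:lattice},
\[
\ell^2\le(\ell-1)^2+4n^2 .
\]
This contradicts $\ell\ge4n^2$.
\end{proof}

\begin{lemma}\label{lem:count}
For every $R>0$, the $R$-neighborhood of $\Sigma$ has area at most $C(R)M$, where $C(R)$ depends only on $R$.
\end{lemma}

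\begin{proof}
Write $\angle p$ for the angle at $p$ in a disc component $\Delta$. The Gauss--Bonnet formula gives
\[
\sum_{p\text{ interior}}(\angle p-2\pi)+\sum_{p\in\partial\Delta}\angle p\le\pi\,\ell(\partial\Delta).
\]
At a singular interior vertex we have $\angle p\le7(\angle p-2\pi)$. So at most $7\pi M/\theta\le21M$ cells contain a singular vertex. Every other vertex lies in at most six cells.

A cell that meets the $R$-neighborhood of $\Sigma$ is connected to a cell containing a singular vertex by a chain of cells. The length of this chain can be bounded in terms of $R$, and if the chain is shortest, then consecutive cells share a non-singular vertex. The claim follows.
\end{proof}

For a continuous function $W\colon D\to[1,3]$, let $d_W$ be the length metric obtained by integrating $W$ along paths in $D$.

\begin{proposition}\label{prop:weight}
For every $\varepsilon\in(0,1)$ there is a constant $C_\varepsilon$, depending only on $\varepsilon$, with the following property. There is a continuous function $W\colon D\to[1,3]$ such that
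\[
\int_DW^2\le(1+\varepsilon)^2|D|+C_\varepsilon M
\quad\text{and}\quad
d^*(f(p),f(q))\le d_W(p,q)+C_\varepsilon
\]
for all vertices $p,q$ of $D$.
\end{proposition}

\begin{proof}
Let $k=\lceil6/\varepsilon\rceil$, $r=2k$ and $R=300r^2$. Choose $W\ge1+\varepsilon$ equal to $3$ within distance $R+k+2$ of $\Sigma$, and equal to $1+\varepsilon$ at distance at least $R+k+3$ from $\Sigma$. The integral estimate follows from Lemma~\ref{lem:count}.

A segment across a cell can be replaced by an arc of the boundary of the cell that is at most twice as long. Hence the $d^*$-distance between the images of two vertices is at most twice their distance in $D$.

Now take a rectifiable path from $p$ to $q$. Cut it into pieces of length $k$ and one last piece of length at most $k$. Choose a vertex within distance $1$ of each division point, using $p$ and $q$ at the ends. The vertices $p',q'$ chosen for a piece of length $k$ are at distance at most $k+2$. There are two cases.
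\begin{itemize}
\item Suppose that $p'$ is at distance more than $R+1$ from $\Sigma$. In the flat ball about $p'$, the vertex $q'$ belongs to $B_r$, because $\sqrt2(k+2)\le r$. By Lemma~\ref{lem:isometric}, either $p'=q'$ or $(f(p'),f(q'))$ is a flat step. Thus $d^*(f(p'),f(q'))\le k+4\le(1+\varepsilon)k$.
\item Otherwise $W=3$ along the piece, and $d^*(f(p'),f(q'))\le2(k+2)\le3k$.
\end{itemize}
In both cases the distance is at most the weighted length of the piece. The last piece contributes at most $2(k+2)$. Summing over the pieces proves the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Properties (1) and (2) were established in Section~\ref{sec:space}. To prove (3), let $Y_\omega$ be an ultralimit of the spaces $Y_m=(Y(\Gamma_m),\lambda_m^{-1}d^*)$, with arbitrary base points. It is complete and geodesic. By Theorem~\ref{thm:SW}, it suffices to show that
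\begin{equation}\label{eq:goal}
\Fill_{Y_\omega}(\gamma)\le(1+\varepsilon)^2\,\frac{\ell(\gamma)^2}{4\pi}
\end{equation}
for every Lipschitz loop $\gamma$ in $Y_\omega$ and every $\varepsilon\in(0,1)$. We fix $\gamma$ and $\varepsilon$. Implicit constants below may depend on them, but not on $m$.

\smallskip
\emph{Step 1: polygons.} Write $\gamma$ as the ultralimit of a Lipschitz bounded sequence $(\gamma_m\colon\Sph^1\to Y_m)$ with $\lim_\omega\ell(\gamma_m)=\ell(\gamma)$. Divide $\Sph^1$ into $N_m=\lceil\lambda_m^{1/2}\rceil$ equal arcs. For each division point, choose a vertex of $\Gamma_m$ within $d^*$-distance $2$ of its image under $\gamma_m$. Join consecutive vertices by chains of steps of least cost. Each of these chains has cost $O(\lambda_m^{1/2})$. Together they form a polygon of total cost
\[
L_m\le\lambda_m\,\ell(\gamma_m)+4N_m .
\]
Let $(D_m,f_m)$ be an optimal filling. Its boundary length is $O(\lambda_m)$. Theorem~\ref{thm:polygon}, with $\mu=O(\lambda_m^{1/2})$ and $\tau=\lambda_m^{-1/8}$, gives
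\begin{equation}\label{eq:area}
\lim\nolimits_\omega\frac{|D_m|}{\lambda_m^2}\le\frac{\ell(\gamma)^2}{4\pi}.
\end{equation}

\smallskip
\emph{Step 2: the diagrams as metric spaces.} Let $W_m$ be the weight given by Proposition~\ref{prop:weight}, and let $X_m=(D_m,\lambda_m^{-1}d_{W_m})$. This is a compact length space. Define $\beta_m\colon\Sph^1\to X_m$ by mapping each of the $N_m$ arcs, at constant speed, onto the part of the boundary path that belongs to the corresponding chain. With $\beta_m(1)$ as the base point of $X_m$, the sequence $(\beta_m)$ is Lipschitz bounded. Let $\beta\colon\Sph^1\to X_\omega$ be its ultralimit.

The mapping cylinder of the boundary path of $D_m$ is a piecewise linear disc. Collapsing it onto $D_m$ gives a Lipschitz disc in $X_m$ that covers each open cell once and maps everything else to the $1$-skeleton. A homotopy within the $1$-skeleton changes its boundary parametrization to $\beta_m$ and adds no area. Therefore
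\[
\Fill_{X_m}(\beta_m)\le\frac1{\lambda_m^2}\int_{D_m}W_m^2\le(1+\varepsilon)^2\frac{|D_m|}{\lambda_m^2}+O(\lambda_m^{-1}).
\]
Theorem~\ref{thm:IW} and \eqref{eq:area} now yield
\begin{equation}\label{eq:limit}
\Fill_{X_\omega}(\beta)\le(1+\varepsilon)^2\,\frac{\ell(\gamma)^2}{4\pi}.
\end{equation}

\smallskip
\emph{Step 3: returning to $Y_\omega$.} Let $F_m\colon X_m\to Y_m$ send a point to the image under $f_m$ of a nearest vertex. By Proposition~\ref{prop:weight}, $F_m$ increases distances by at most $O(\lambda_m^{-1})$. By construction, the uniform distance between $F_m\circ\beta_m$ and $\gamma_m$ is $O(\lambda_m^{-1/2})$. Hence the maps $F_m$ induce a $1$-Lipschitz map $F\colon X_\omega\to Y_\omega$ with $F\circ\beta=\gamma$. So \eqref{eq:limit} implies \eqref{eq:goal}, and Theorem~\ref{thm:main} is proved.\qed

\section{Applications}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
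Let $G$ act properly and cocompactly on a systolic or quadric complex with $1$-skeleton $\Gamma$. By parts (1) and (2) of Theorem~\ref{thm:main}, the action of $G$ on $Y(\Gamma)$ is metrically proper and cobounded. By part (3), all asymptotic cones of $Y(\Gamma)$ are $\CAT(0)$. An orbit map is a quasi-isometry, so it induces bi-Lipschitz homeomorphisms between the asymptotic cones of $G$ and those of $Y(\Gamma)$.

Finitely presented $C(6)$ groups are systolic by \cite{Wis03,OP18}, and Artin groups of large type are systolic by \cite{HO20}. Finitely presented $C(4)$--$T(4)$ groups are quadric by \cite{Hod20}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Let $\psi(r)$ be the supremum of $d^*(p,q)-|\bar p-\bar q|$ over all $\Gamma$, all geodesic triangles in $Y(\Gamma)$ of perimeter at most $r$, and all points $p,q$ on them. Then $0\le\psi(r)\le r$.

Suppose that $\psi(r_m)>\varepsilon r_m$ for some $\varepsilon>0$ and some $r_m\to\infty$. Choose graphs $\Gamma_m$ and triangles that witness this, and rescale by $r_m^{-1}$, with base points on the triangles. In the ultralimit we obtain a geodesic triangle and two points on it. Comparison distances depend continuously on the side lengths and on the positions of the points. So the two limit points violate the $\CAT(0)$ inequality by at least $\varepsilon$. This contradicts part (3) of Theorem~\ref{thm:main}.
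\end{proof}

\begin{thebibliography}{LWY20}

\bibitem[ABH18]{ABH18} O.~Angel, I.~Benjamini, and N.~Horesh, An isoperimetric inequality for planar triangulations, \emph{Discrete Comput. Geom.} 59 (2018), 802--809.

\bibitem[Ban88]{Ban88} H.-J.~Bandelt, Hereditary modular graphs, \emph{Combinatorica} 8 (1988), 149--157.

\bibitem[BH99]{BH99} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bow16]{Bow16} B.~H.~Bowditch, Some properties of median metric spaces, \emph{Groups Geom. Dyn.} 10 (2016), 279--317.

\bibitem[BZ88]{BZ88} Yu.~D.~Burago and V.~A.~Zalgaller, \emph{Geometric inequalities}, Springer, 1988.

\bibitem[Che00]{Che00} V.~Chepoi, Graphs of some $\CAT(0)$ complexes, \emph{Adv. in Appl. Math.} 24 (2000), 125--179.

\bibitem[DMS25]{DMS25} M.~G.~Durham, Y.~Minsky, and A.~Sisto, Asymptotically $\CAT(0)$ spaces, $\mathcal Z$-structures, and the Farrell--Jones conjecture, preprint, 2025.

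\bibitem[Els09]{Els09} T.~Elsner, Flats and the flat torus theorem in systolic spaces, \emph{Geom. Topol.} 13 (2009), 661--698.

\bibitem[FJ87]{FJ87} M.~Farber and R.~E.~Jamison, On local convexity in graphs, \emph{Discrete Math.} 66 (1987), 231--247.

\bibitem[Gro93]{Gro93} M.~Gromov, Asymptotic invariants of infinite groups, in \emph{Geometric group theory, Vol.~2}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[Hag03]{Hag03} F.~Haglund, Complexes simpliciaux hyperboliques de grande dimension, preprint, 2003.

\bibitem[HO20]{HO20} J.~Huang and D.~Osajda, Large-type Artin groups are systolic, \emph{Proc. Lond. Math. Soc.} 120 (2020), 95--123.

\bibitem[Hod20]{Hod20} N.~Hoda, Quadric complexes, \emph{Michigan Math. J.} 69 (2020), 241--271.

\bibitem[IW26]{IW26} T.~Ikonen and S.~Wenger, Ultralimits of Sobolev maps and stability of Dehn functions, arXiv:2603.05246.

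\bibitem[J\'S06]{JS06} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, Simplicial nonpositive curvature, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 104 (2006), 1--85.

\bibitem[Kar11]{Kar11} A.~Kar, Asymptotically $\CAT(0)$ groups, \emph{Publ. Mat.} 55 (2011), 67--91.

\bibitem[LW18]{LW18} A.~Lytchak and S.~Wenger, Isoperimetric characterization of upper curvature bounds, \emph{Acta Math.} 221 (2018), 159--202.

\bibitem[LWY20]{LWY20} A.~Lytchak, S.~Wenger, and R.~Young, Dehn functions and H\"older extensions in asymptotic cones, \emph{J. Reine Angew. Math.} 763 (2020), 79--109.

\bibitem[OP09]{OP09} D.~Osajda and P.~Przytycki, Boundaries of systolic groups, \emph{Geom. Topol.} 13 (2009), 2807--2880.

\bibitem[OP18]{OP18} D.~Osajda and T.~Prytu{\l}a, Classifying spaces for families of subgroups for systolic groups, \emph{Groups Geom. Dyn.} 12 (2018), 1005--1060.

\bibitem[Ope26]{Ope26} OpenAI, A hyperbolic group with no geometric $\CAT(0)$ action, preprint, 2026, \texttt{github.com/openai/math}.

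\bibitem[SC83]{SC83} V.~P.~Soltan and V.~D.~Chepoi, Conditions for invariance of set diameters under $d$-convexification in a graph, \emph{Cybernetics} 19 (1983), 750--756.

\bibitem[SW25]{SW25} S.~Stadler and S.~Wenger, Isoperimetric inequalities vs upper curvature bounds, \emph{Geom. Topol.} 29 (2025), 829--862.

\bibitem[Wen19]{Wen19} S.~Wenger, Spaces with almost Euclidean Dehn function, \emph{Math. Ann.} 373 (2019), 1177--1210.

\bibitem[Wis03]{Wis03} D.~T.~Wise, Sixtolic complexes and their fundamental groups, preprint, 2003.

\bibitem[Wis04]{Wis04} D.~T.~Wise, Cubulating small cancellation groups, \emph{Geom. Funct. Anal.} 14 (2004), 150--214.

\end{thebibliography}

\end{document}
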